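# The parabolic inverse problem with data at the initial time: non-uniqueness and a sharp Gevrey threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bukhgeim–Klibanov theorem determines a time-independent potential or source in a parabolic equation from one set of lateral Cauchy data and the solution at an intermediate time. Whether the intermediate time can be replaced by the initial time is a long-standing question. We show that it cannot. In every dimension, two different smooth potentials can have smooth solutions with the same positive initial value and the same Cauchy data on the whole boundary for all time. We also find the exact regularity that restores uniqueness. If one solution is of Gevrey class 2 in time, uniqueness holds for general elliptic operators, from an arbitrarily small part of the boundary, with no condition on the rest. It fails in every Gevrey class $s>2$. The inverse source problem has the same threshold.

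## 1. Introduction

### The problem

Imanuvilov, Kian and Yamamoto [IKY] determine a parabolic coefficient that is independent of one variable $x_n$, using lateral data and data on the end $x_n=0$ of a cylinder. They reflect the solution across that end and apply a Carleman estimate. The basic problem of this kind is the one where the missing variable is time and the end is $t=0$. In that case no reflection is available.

Let $\Omega\subset\mathbb R^n$ be a smooth bounded connected domain, let $\Gamma\subset\partial\Omega$ be nonempty and relatively open, and put $Q=\Omega\times(0,T)$. Let

$$L=\sum g_{ij}(x)\partial_i\partial_j+\sum g_i(x)\partial_i+g_0(x)$$

have real coefficients, with $(g_{ij})\in C^1(\overline\Omega)$ symmetric and positive definite and $g_i,g_0\in L^\infty(\Omega)$. Write $H^{2,1}(Q)=L^2(0,T;H^2(\Omega))\cap H^1(0,T;L^2(\Omega))$.

**Coefficient problem.** Suppose that

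$$\begin{gathered}\partial_tu_j=Lu_j-q_j(x)u_j\ \text{ in }Q,\qquad u_j(\cdot,0)=a\qquad(j=0,1),\\ u_0=u_1,\quad\partial_\nu u_0=\partial_\nu u_1\ \text{ on }\Gamma\times(0,T),\end{gathered}\tag{C}$$

where $|a|\ge c_0>0$. Must $q_0=q_1$?

**Source problem.** Suppose that

$$\partial_tu-Lu=R(x,t)f(x)\ \text{ in }Q,\qquad u(\cdot,0)=0,\qquad u=\partial_\nu u=0\ \text{ on }\Gamma\times(0,T),\tag{S}$$

where $|R(\cdot,0)|\ge c_0>0$. Must $f=0$?

### What was known

If the conditions at $t=0$ are imposed instead at some $t_0\in(0,T)$, both answers are yes under mild smoothness assumptions. This is due to Bukhgeim and Klibanov [BK]; Imanuvilov and Yamamoto [IY98] proved Lipschitz stability. The endpoint case is described in [IY24] as having been "a severe open problem even for the one-dimensional parabolic equation". To my knowledge, the best results for $t_0=0$ are the following.

- Klibanov [K] proved uniqueness for equations posed in all of $\mathbb R^n$, with the coefficient known outside a ball, by passing to a wave equation.
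- Imanuvilov and Yamamoto [IY22] treated (C) under the homogeneous Neumann condition on all of $\partial\Omega$, with geometric conditions including $\Gamma\supset\{(x-x_0)\cdot\nu\ge0\}$. They also solved (S) when $R$ is independent of $x$.
- In [IY23] they allowed arbitrary $\Gamma$ in (C), again under the homogeneous Neumann condition, when the Fourier coefficients of $a$ decay sufficiently fast.
- In [IY24] they solved (C) for $n=1$ with Cauchy data at one endpoint, provided that either the flux there vanishes or the potential is known near that endpoint.

### New results

For a Banach space $X$, let $G^s([0,T];X)$ be the set of smooth functions $g:[0,T]\to X$ such that, for some $M$,

$$\sup_t\|\partial_t^kg(t)\|_X\le M^{k+1}(k!)^s\qquad(k\ge0).$$

Let $G^s_+$ be the set of real $h\in C^\infty(\mathbb R)$ that vanish for $t\le0$ and belong to $G^s([0,T];\mathbb R)$ for every $T$.

**Theorem 1 (the coefficient problem is not unique).** *Let $n\ge1$, $s>2$, and let $B\subset\mathbb R^n$ be the unit ball. Let $a\in C^\infty(\overline B)$ be positive and radial, with $a=|x|^{-(n-1)/2}$ for $|x|\ge1/3$. Put $q_0=\Delta a/a$. There are a real $q_1\in C^\infty(\overline B)$ with $q_1\ne q_0$ and a function $h\in G^s_+$ such that the solutions of*

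$$\partial_tu_j=\Delta u_j-q_ju_j,\qquad u_j(\cdot,0)=a,\qquad u_j|_{\partial B}=1+h(t)$$

*belong to $C^\infty(\overline B\times[0,\infty))$ and satisfy*

$$\partial_\nu u_0=\partial_\nu u_1\quad\text{on }\partial B\times[0,\infty).$$

*Moreover, $u_0\in G^s([0,T];L^\infty(B))$ for every $T$.*

For $n=1$ one can take $a\equiv1$ and $q_0\equiv0$. So the two alternative hypotheses of [IY24] cannot both be dropped, even when Cauchy data are given at both endpoints.

**Theorem 2 (the source problem is not unique).** *Let $n\ge1$, $s>2$, $T>0$, $\varepsilon>0$, and let $B\subset\mathbb R^n$ be any ball. There are a nonzero real $f\in C^\infty(\mathbb R^n)$ supported in $\overline B$ and $h\in G^s_+$ with the following properties. The function $R=1+h(t)f(x)$ satisfies $|R-1|\le\varepsilon$ on $\mathbb R^n\times[0,T]$, and the Duhamel solution of*

$$\partial_tu-\Delta u=Rf\ \text{ in }\mathbb R^n\times(0,\infty),\qquad u(\cdot,0)=0,$$

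*vanishes outside $B$ for all $t\ge0$.*

Taking $\overline B\subset\Omega$ gives a counterexample to (S) in every domain, with $\Gamma=\partial\Omega$.

**Theorem 3 (uniqueness at Gevrey order 2).** *Let $\Omega,\Gamma,L,T$ be arbitrary as above. If $f\in L^2(\Omega)$ and $u\in H^{2,1}(Q)$ satisfy (S), and $R\in G^2([0,T];L^\infty(\Omega))$, then $f=0$ and $u=0$.*

**Corollary 4.** *If $q_j\in L^\infty(\Omega)$ and $u_j\in H^{2,1}(Q)$ satisfy (C), and $u_0\in G^2([0,T];L^\infty(\Omega))$, then $q_0=q_1$.*

The corollary follows by applying Theorem 3 to $u_1-u_0$, with the operator $L-q_1$, $R=u_0$ and $f=q_0-q_1$. Thus, for both problems, **Gevrey regularity of order $s$ in time guarantees uniqueness if and only if $s\le2$.**

Here are two cases where the hypothesis of Corollary 4 is easily checked.

1. In the setting of Theorem 1, $\partial_t^k(u_0-a)$ solves the equation with zero initial value and boundary value $h^{(k)}$. By the maximum principle, $h\in G^s_+$ implies $u_0\in G^s([0,T];L^\infty)$. Hence every input $h\in G^2_+$ distinguishes $q_0$ from all other bounded potentials.
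2. Let $\mathcal A=-\Delta+q_0$ with the Neumann condition, and let $a\in D(e^{\delta|\mathcal A|^{1/2}})$ for some $\delta>0$. Then $\|\mathcal A^ke^{-t\mathcal A}a\|_{L^2}\le C\delta^{-2k}(2k)!$ on $[0,T]$. Since $D(\mathcal A^N)\subset L^\infty$ for large $N$, the hypothesis holds.

The boundary input in Theorem 1 is inhomogeneous. We do not decide the special case of (C) with a homogeneous Neumann condition, small $\Gamma$ and merely smooth $a$.

### Method

Both counterexamples reduce to an equation $N(\lambda)/\lambda+\hat h(\lambda)D(\lambda)=0$ for the Laplace transform of $h$. We choose a profile whose oscillation accelerates at the boundary, which makes $N$ extremely small. The function $D$ contains the square of the profile, which has a non-oscillating part, so $D$ is much larger. For potentials, this square comes from an exact identity for the second Born term (Lemma 9).

For Theorem 3 we reach $t=0$ through Taylor polynomials of degree about $k$, centred at times of order $1/k$. We control them by a Carleman estimate with parameter of order $k$.

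## 2. Laplace integrals

Fix $s>2$ and an integer $m\ge4$ with $2+2/m\le s$. Put $\beta=m/(m+1)$. Throughout Sections 2–4,

$$\zeta\in S=\{\zeta\ne0:|\arg\zeta|\le\pi/4\},\qquad\sigma=\operatorname{Re}\zeta\ge|\zeta|/\sqrt2,\qquad\lambda=\zeta^2.$$

A function of $\zeta$ is called **tiny** if it is $O(e^{-c|\zeta|^\beta})$ for some $c>0$ as $\zeta\to\infty$ in $S$. Define

$$b(\xi)=\exp\left(-\tfrac12\log^2\xi\right),\qquad I(\zeta)=\int_0^\infty b(\xi)^2e^{-\zeta\xi}\,d\xi.$$

The function $b$ increases on $(0,1]$ and vanishes to infinite order at $0$.

**Lemma 5.**

(a) *$|I(\zeta)|\ge I(|\zeta|)/3$ for $\zeta\in S$.*

(b) *$I(\rho)\ge e^{-2}\rho^{-1}e^{-\log^2\rho}$ for $\rho\ge2$.*

(c) *For fixed $K>1$ and large $\rho$, $I(\rho/K)\le C\rho^{2\log K}I(\rho)$.*

*Proof.* (a) Write $\zeta=\rho e^{i\vartheta}$ and rotate the path to $\xi=e^{y-i\vartheta}$, $y\in\mathbb R$. This gives

$$I(\zeta)=e^{\vartheta^2-i\vartheta}\int_{\mathbb R}e^{2i\vartheta y}e^{-\Theta(y)}\,dy,\qquad\Theta(y)=y^2-y+\rho e^y.$$

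Let $y_0$ minimize $\Theta$. Since $\Theta''\ge2$, integration by parts gives

$$I(\rho)=\int e^{-\Theta}=\int(y-y_0)\Theta'e^{-\Theta}\ge2\int(y-y_0)^2e^{-\Theta}.$$

Therefore

$$|I(\zeta)|\ge\int\cos\bigl(2\vartheta(y-y_0)\bigr)e^{-\Theta}\ge(1-\vartheta^2)I(\rho)\ge I(\rho)/3.$$

(b) Integrate over $[1/\rho,2/\rho]$ only.

(c) Since $b(K\xi)^2\le\xi^{-2\log K}b(\xi)^2$,

$$I(\rho/K)\le K\int_0^\infty\xi^{-2\log K}b^2e^{-\rho\xi}\,d\xi.$$

The part $\xi\ge1/\rho$ of this integral is at most $\rho^{2\log K}I(\rho)$. The function $\xi^{-2\log K}b^2$ increases on $(0,1/K]$. So the remaining part is at most $\rho^{2\log K-1}e^{-\log^2\rho}$, and (b) applies. ∎

By (b), a tiny function remains tiny after division by $I(|\zeta|)$ or $I(2|\zeta|)$.

**Lemma 6.** *Fix $\ell>0$. Let $E(\cdot,\zeta)$ be holomorphic near the disc $|\xi|\le\ell$, with $|E(\xi,\zeta)|\le C|e^{-\zeta\xi}|$ on that disc. Then, for $j=1,2$,*

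$$\int_0^\ell b(\xi)^j\cos(\kappa\xi^{-m})E(\xi,\zeta)\,d\xi$$

*is tiny, uniformly in $\kappa\ge1$.*

*Proof.* Treat the exponentials $e^{\pm i\kappa\xi^{-m}}$ separately. Put $\delta=\pi/(4m)$. Replace $[0,\ell]$ by the segment from $0$ to $\ell e^{\mp i\delta}$, followed by the circular arc to $\ell$. In the enclosed sector,

$$|b|\le C,\qquad|e^{\pm i\kappa\xi^{-m}}|\le1,\qquad|e^{-\zeta\xi}|\le e^{-|\zeta||\xi|/2}.$$

This justifies the deformation, and the arc contributes $O(e^{-\ell|\zeta|/2})$. On the segment the integrand is bounded by

$$C\exp\left(-\tfrac12(|\xi|^{-m}+|\zeta||\xi|)\right)\le Ce^{-|\zeta|^\beta/2}.\qquad∎$$

**Lemma 7.** *Let $H$ be holomorphic near the half-plane $\operatorname{Re}\lambda\ge\lambda_0>0$ and real on the real axis. Suppose $|H(\lambda)|\le Ce^{-c|\lambda|^{\beta/2}}$ there. Then*

$$h(t)=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=\lambda_0}e^{\lambda t}H(\lambda)\,d\lambda$$

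*belongs to $G^s_+$. Each derivative of $h$ is $O(e^{\lambda_0t})$, and its Laplace transform $\hat h$ equals $H$ for $\operatorname{Re}\lambda>\lambda_0$.*

*Proof.* The function $h$ is real by symmetry. Moving the line to the right shows that $h(t)=0$ for $t\le0$. Differentiating under the integral gives $|h^{(k)}(t)|\le M^{k+1}(k!)^{2/\beta}e^{\lambda_0t}$, and $2/\beta=2+2/m\le s$. Fourier inversion gives $\hat h=H$. ∎

## 3. Proof of Theorem 2

By translation and parabolic scaling, assume that $B$ is the unit ball. Write $\xi=1-|x|$ and $\omega_n=|\mathbb S^{n-1}|$. For $n=1$, "radial" means even and $\omega_1=2$.

Let $\Phi(z)$ be the mean of $e^{z\theta_1}$ over $\theta\in\mathbb S^{n-1}$. The standard asymptotics of modified Bessel functions give

$$\Phi(z)=c_nz^{-(n-1)/2}e^z\bigl(1+O(|z|^{-1})\bigr),\qquad|\arg z|\le\pi/3.$$

The function $\Psi(x)=\Phi(\zeta|x|)/\Phi(\zeta)$ solves $\Delta\Psi=\lambda\Psi$ and equals $1$ on $\partial B$. Uniformly for complex $|\xi|\le1/4$,

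$$E(\xi,\zeta):=(1-\xi)^{(n-1)/2}\frac{\Phi(\zeta(1-\xi))}{\Phi(\zeta)}=e^{-\zeta\xi}\bigl(1+O(|\zeta|^{-1})\bigr).$$

Choose a smooth cutoff $\chi$ with $\chi=1$ on $[0,1/8]$ and $\chi=0$ on $[1/4,\infty)$. For $\kappa\ge1$, set

$$f(x)=\chi(\xi)(1-\xi)^{-(n-1)/4}b(\xi)\cos(\kappa\xi^{-m})\quad\text{in }B,$$

and $f=0$ outside $B$. This function is smooth, and its sup norm is bounded uniformly in $\kappa$. Put

$$N=\int_Bf\Psi\,dx,\qquad D=\int_Bf^2\Psi\,dx=\omega_n\int_0^{1/4}\chi^2b^2\cos^2(\kappa\xi^{-m})E\,d\xi.$$

In both integrals, the region $\xi\ge1/8$ contributes $O(e^{-\sigma/8})$. By Lemma 6, uniformly in $\kappa$, the function $N$ is tiny and

$$D=\tfrac12\omega_nI(\zeta)+O\bigl(|\zeta|^{-1}I(\sigma)\bigr)+\text{tiny}.$$

Lemma 5(c) gives $I(\sigma)\le I(|\zeta|/\sqrt2)\le C|\zeta|^{\log2}I(|\zeta|)$, and $\log2<1$. By Lemma 5(a), we conclude that $|D|\ge cI(|\zeta|)$ for $\operatorname{Re}\lambda\ge\lambda_0$, with $c$ and $\lambda_0$ independent of $\kappa$.

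Lemma 7 now gives $h\in G^s_+$ with $\hat h=-N/(\lambda D)$, and the bound on $\hat h$ is uniform in $\kappa$. For fixed $\lambda$, the Riemann–Lebesgue lemma gives $N\to0$ as $\kappa\to\infty$. By dominated convergence, $h\to0$ uniformly on $[0,T]$. Fix $\kappa$ so large that $|hf|\le\varepsilon$ for $0\le t\le T$.

Solve $\partial_tu-\Delta u=f+hf^2$ in $B$ with zero initial and Dirichlet data. The solution is radial and grows at most exponentially. For large $\operatorname{Re}\lambda$, Green's formula gives

$$-\int_{\partial B}\partial_\nu\hat u=\int_B\left(\frac f\lambda+\hat hf^2\right)\Psi\,dx=\frac N\lambda+\hat hD=0.$$

Hence $\partial_\nu u=0$ on $\partial B$ for all time. The extension of $u$ by zero therefore solves the equation in $\mathbb R^n\times(0,\infty)$. By uniqueness of bounded solutions on finite time intervals, it is the Duhamel solution. ∎

## 4. Proof of Theorem 1

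### 4.1. The potential

For $\xi>0$ put

$$Y(\xi)=b(\xi)\cos(\xi^{-m}),\qquad F=Y'',\qquad F^*(\xi)=\sup_{(0,\xi]}|F|.$$

Extend $F$ to an odd function on $\mathbb R$, and set $F^*(0)=0$. Then $F$ is smooth and each of its derivatives is bounded. For small $\xi$ we have $F^*(\xi)\le C\xi^{-2m-2}b(\xi)$. Since $b$ vanishes to infinite order,

$$F^*(\xi)^3\le C\xi^{m+1}b(\xi)^2\qquad(0<\xi\le1).\tag{4.1}$$

We correct $F$ by solving a wave equation sideways, as in the classical Volterra approach to one-dimensional inverse problems [R]. Let $M_F=\sup|F|$ and choose $0<\ell\le1/8$ with $16\ell^2M_F\le1$. On $[0,2\ell]\times\mathbb R$ consider

$$w(\xi,y)=\frac{F(\xi+y)+F(\xi-y)}2+\frac12\int_0^\xi\int_{|y'-y|\le\xi-\eta}w(\eta,0)\,w(\eta,y')\,dy'\,d\eta.\tag{4.2}$$

Work in the set of real continuous functions that are even in $y$ and satisfy $|w(\xi,y)|\le2F^*(\xi+|y|)$. The triangle of integration has area $\xi^2$, and $\eta+|y'|\le\xi+|y|$ on it. So the last term of (4.2) is bounded by

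$$2\xi^2F^*(\xi+|y|)^2\le\tfrac12F^*(\xi+|y|).$$

Its Lipschitz constant in the sup norm is at most $8\ell^2M_F\le1/2$. Hence (4.2) has a solution in this set.

Now regard $w(\eta,0)$ as a given coefficient. The resulting linear equation is a contraction on functions with $k$ bounded continuous $y$-derivatives, for every $k$. Thus all $\partial_y^kw$ are bounded and continuous. Differentiating (4.2) gives

$$w_{\xi\xi}=w_{yy}+w(\xi,0)w,\qquad w(0,y)=0,\qquad w_\xi(0,y)=F'(y).\tag{4.3}$$

By induction, $w$ is smooth and each derivative is bounded.

Let $q(\xi)=\chi(\xi)w(\xi,0)$, where $\chi$ is now a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[0,\ell]$ and supported in $[0,2\ell)$. Then

$$|q|\le2F^*,\qquad|q-F|\le C(F^*)^2\qquad\text{on }[0,\infty).\tag{4.4}$$

For $\xi\ge\ell$, the second bound holds simply because $F^*(\ell)>0$. The first bound shows that $q$ vanishes to infinite order at $0$. Define

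$$q_1(x)=q_0(x)+q(1-|x|).$$

### 4.2. Two integrals on an interval

On $C[0,1/2]$ define

$$\mathcal G\psi(\xi)=\frac1{2\zeta}\int_0^{2\ell}e^{-\zeta|\xi-\eta|}q(\eta)\psi(\eta)\,d\eta.$$

For large $\zeta\in S$, this operator has norm at most $1/4$, both for the sup norm and for $\|\psi\|_*=\sup e^{\sigma\xi}|\psi(\xi)|$. The function $J=(1+\mathcal G)^{-1}e^{-\zeta\xi}$ satisfies

$$J''=(\zeta^2+q)J,\qquad|J|+|\zeta|^{-1}|J'|\le Ce^{-\sigma\xi}.$$

Put

$$N_0(\zeta)=\int_0^{2\ell}qJ\,d\xi,\qquad D_0(\zeta)=\int_0^{2\ell}qJe^{-\zeta\xi}\,d\xi.$$

**Lemma 8.** *$N_0$ is tiny.*

*Proof.* Let $W(\xi)=\int_0^\infty e^{-\zeta y}w(\xi,y)\,dy$. Since $w$ is even in $y$, (4.3) gives, on $[0,\ell]$,

$$W''=(\zeta^2+q)W-\zeta q,\qquad W(0)=0,\qquad W'(0)=\zeta^3\int_0^\infty e^{-\zeta y}Y(y)\,dy.$$

Therefore $(WJ'-W'J)'=\zeta qJ$ on $[0,\ell]$, and

$$\zeta N_0(\zeta)=W'(0)J(0)+O(|\zeta|e^{-\sigma\ell}).$$

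By Lemma 6, $W'(0)$ is tiny. ∎

**Lemma 9.** *$|D_0(\zeta)|\ge\frac12|\zeta|^2I(2|\zeta|)$ for large $\zeta\in S$.*

*Proof.* Call a quantity *negligible* if it is $o(I(2|\zeta|))$. Tiny functions are negligible. Since $\sigma-|\zeta|/2\ge|\zeta|/5$ and $2\log4<3$, Lemma 5(c) gives

$$|\zeta|\int_0^1\xi^{m+1}b^2e^{-\sigma\xi}\,d\xi\le C|\zeta|^{-m}I(|\zeta|/2)\le C|\zeta|^{3-m}I(2|\zeta|).\tag{4.5}$$

This is negligible because $m\ge4$. By (4.1), so is

$$\mathcal R=\int_0^\infty(1+\xi)F^*(\xi)^3e^{-\sigma\xi}\,d\xi.$$

*Step 1: reduction to a quadratic term.* Put $z=2\zeta$. We compare $D_0(\zeta)$ with $N_0(z)$. In each, insert the expansion

$$J=e^{-\zeta\xi}-\mathcal Ge^{-\zeta\xi}+\mathcal G^2J,$$

with $z$ in place of $\zeta$ for $N_0(z)$. The terms containing $\mathcal G^2J$ are bounded by

$$C\iiint_{[0,2\ell]^3}|q(\xi)q(\eta)q(\eta')|\,e^{-\sigma(|\xi-\eta|+|\eta-\eta'|+\eta')}\le C\mathcal R.$$

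Here we used (4.4), the monotonicity of $F^*$, and $|\xi-\eta|+|\eta-\eta'|+\eta'\ge\max(\xi,\eta,\eta')$. Ordering the variables in the quadratic terms, we get

$$D_0(\zeta)=\int qe^{-z\xi}-\frac2z\iint_{0<\eta<\xi}q(\xi)q(\eta)e^{-z\xi}+O(\mathcal R),$$

$$N_0(z)=\int qe^{-z\xi}-\frac1{2z}\iint_{0<\eta<\xi}q(\xi)q(\eta)e^{-z\xi}\bigl(1+e^{-z(\xi-\eta)}\bigr)+O(\mathcal R).$$

By (4.4), $|q(\xi)q(\eta)-F(\xi)F(\eta)|\le CF^*(\xi)^3$ for $\eta<\xi$. Subtracting the two expansions and using Lemma 8, we find that $D_0(\zeta)$ differs by a negligible quantity from

$$\mathcal B=\frac1{2z}\iint_{0<\eta<\xi}F(\xi)F(\eta)e^{-z\xi}\bigl(e^{-z(\xi-\eta)}-3\bigr)\,d\eta\,d\xi.$$

*Step 2: an exact identity.* Define

$$Z(\xi)=\int_0^\xi e^{-z(\xi-\eta)}Y'(\eta)\,d\eta,\qquad\langle g\rangle=\int_0^\infty g(\xi)e^{-z\xi}\,d\xi.$$

Then

$$\int_0^\xi F=Z'+zZ,\qquad F=Z''+zZ',\qquad\int_0^\xi e^{-z(\xi-\eta)}F(\eta)\,d\eta=Z'.$$

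Hence $2z\mathcal B=-\langle(Z''+zZ')(2Z'+3zZ)\rangle$. Since $Z(0)=Z'(0)=0$, integration by parts gives

$$\langle Z'Z''\rangle=\tfrac z2\langle Z'^2\rangle,\qquad\langle ZZ'\rangle=\tfrac z2\langle Z^2\rangle,\qquad\langle ZZ''\rangle=\tfrac{z^2}2\langle Z^2\rangle-\langle Z'^2\rangle.$$

The terms $\langle Z'^2\rangle$ cancel, leaving

$$\mathcal B=-\tfrac32z^2\langle Z^2\rangle.\tag{4.6}$$

*Step 3: evaluation.* Integration by parts gives

$$Z=Y-z\int_0^\xi e^{-z(\xi-\eta)}Y(\eta)\,d\eta.\tag{4.7}$$

Since $|z|\le\sqrt2\operatorname{Re}z$, we have $|Z|\le C$ on $(0,\infty)$ and $|Z|\le Cb$ on $(0,1]$.

Next, $Y=-m^{-1}\xi^{m+1}b\cdot(\sin\xi^{-m})'$, and $\xi^{m+1}b$ increases on $(0,1]$. Thus $|\int_0^\xi Y|\le C\xi^{m+1}b(\xi)$ there. One more integration by parts in (4.7) gives

$$|Z-Y|\le C|\zeta|\xi^{m+1}b\qquad\text{on }(0,1].$$

By (4.5), $\langle Z^2-Y^2\rangle$ is negligible. Finally, $Y^2=\frac12b^2\bigl(1+\cos(2\xi^{-m})\bigr)$, so Lemma 6 gives $\langle Y^2\rangle=\frac12I(z)+\text{tiny}$. Together with (4.6), this yields

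$$D_0(\zeta)=-3\zeta^2I(2\zeta)+o\bigl(|\zeta|^2I(2|\zeta|)\bigr).$$

Lemma 5(a) completes the proof. ∎

In particular $q\not\equiv0$, so $q_1\ne q_0$.

### 4.3. Passing to the ball

For large $\operatorname{Re}\lambda$, let $\Psi_j$ solve

$$(\lambda-\Delta+q_j)\Psi_j=0\ \text{ in }B,\qquad\Psi_j|_{\partial B}=1.$$

These functions are radial, holomorphic in $\lambda$, and real for real $\lambda$. Write $\Psi_j=a\,\psi_j(\xi)$, where $\xi=1-|x|$. For $|x|\ge1/3$ we have $a^2|x|^{n-1}=1$, and consequently $(\Delta-q_0)(a\psi)=a\psi''$. Thus, on $[0,1/2]$,

$$\psi_0''=\zeta^2\psi_0,\qquad\psi_1''=(\zeta^2+q)\psi_1.$$

We claim that, for some $\alpha=\alpha(\zeta)\ne0$ and uniformly on $[0,1/2]$,

$$\psi_1=\alpha\bigl(J+O(e^{-\sigma/2})\bigr),\qquad\psi_0=e^{-\zeta\xi}+O(e^{-\sigma/2}).\tag{4.8}$$

The equation for $\psi_1$ implies $(1+\mathcal G)\psi_1=\alpha e^{-\zeta\xi}+\alpha'e^{\zeta\xi}$ for some constants $\alpha,\alpha'$. Near $\xi=1/2$, therefore,

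$$\psi_1=\alpha''e^{-\zeta\xi}+\alpha'e^{\zeta\xi},\qquad|\alpha''|\le|\alpha|+\tfrac14\|\psi_1\|_*.$$

In $|x|\le1/2$, the function $v=\Psi_1/a$ satisfies $\nabla\cdot(a^2\nabla v)=\zeta^2a^2v$. Hence

$$-\omega_n\bigl(\psi_1'\overline{\psi_1}\bigr)(1/2)=\int_{|x|<1/2}a^2\bigl(|\nabla v|^2+\zeta^2|v|^2\bigr)\,dx.$$

Multiply by $\bar\zeta$ and take real parts. This gives $|\zeta\psi_1+\psi_1'|\le|\zeta\psi_1-\psi_1'|$ at $\xi=1/2$, that is, $|\alpha'|e^\sigma\le|\alpha''|$. Consequently

$$\tfrac34\|\psi_1\|_*\le|\alpha|+|\alpha'|e^\sigma\le2|\alpha|+\tfrac14\|\psi_1\|_*.$$

It follows that $1\le\|\psi_1\|_*\le4|\alpha|$ and $|\alpha'|\le2|\alpha|e^{-\sigma}$. Applying $(1+\mathcal G)^{-1}$ in the sup norm proves the first part of (4.8). The second part follows from the same argument with $q=0$, together with $\psi_0(0)=1$.

By (4.8),

$$N:=\int_B(q_1-q_0)\,a\,\Psi_1\,dx=\omega_n\alpha\bigl(N_0+O(e^{-\sigma/2})\bigr),$$

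$$D:=\int_B(q_1-q_0)\Psi_0\Psi_1\,dx=\omega_n\alpha\bigl(D_0+O(e^{-\sigma/2})\bigr).$$

Both functions are holomorphic in $\lambda$ and real for real $\lambda$. Lemmas 8 and 9 show that $D\ne0$ in a right half-plane and that $N/D$ is tiny. Lemma 7 gives $h\in G^s_+$ with

$$\hat h=-\frac N{\lambda D}.$$

### 4.4. The two solutions

Let $u_0,u_1$ be the solutions in Theorem 1 for this $h$. The function $a$ is stationary for the potential $q_0$, and $h$ vanishes to infinite order at $0$. So $u_0$ satisfies the compatibility conditions of all orders and is smooth on $\overline B\times[0,\infty)$ [LSU, Chapter IV]. Its Gevrey regularity was checked in Section 1. Its Laplace transform is $\hat u_0=a/\lambda+\hat h\Psi_0$.

The difference $U=u_1-u_0$ solves

$$(\partial_t-\Delta+q_1)U=-(q_1-q_0)u_0$$

with zero initial and Dirichlet data. The right side is smooth and vanishes to infinite order on $\partial B$. Hence all compatibility conditions hold, and $U$ is smooth as well. It is radial, and each of its derivatives grows at most exponentially in $t$.

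For large $\operatorname{Re}\lambda$, Green's formula with $\Psi_1$ gives

$$\int_{\partial B}\partial_\nu\hat U=\int_B(q_1-q_0)\hat u_0\Psi_1\,dx=\frac N\lambda+\hat hD=0.$$

Since $U$ is radial, $\partial_\nu U=0$ on $\partial B\times[0,\infty)$. This proves Theorem 1. ∎

## 5. Proof of Theorem 3

The use of an extra elliptic variable for parabolic uniqueness appears in [Lin], and for this inverse problem in [IY23]. The trace argument in Step 2 follows [IKY].

### Reduction to a local statement

Absorbing $R(\cdot,0)$ into $f$, we may assume that

$$R(\cdot,0)=1,\qquad\|\partial_t^lR\|_\infty\le M^{l+1}(l!)^2,\qquad M\ge1.$$

Enlarge $\Omega$ by a small ball centred at a point of $\Gamma$. Extend $u$ and $f$ by zero, $R$ by $1$, and $L$ with the same regularity. Since the Cauchy data vanish, the extended $u$ belongs to $H^{2,1}$ and solves the equation. We keep the name $\Omega$ for the enlarged domain. The largest open set $\mathcal O\subset\Omega$ such that $f=0$ in $\mathcal O$ and $u=0$ in $\mathcal O\times(0,T)$ is now nonempty.

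**Proposition 10.** *For each $d\in(0,1]$ there is $r_0>0$ with the following property. If $B(x_0,2d)\Subset\Omega$, $0<r\le r_0$ and $B(x_0,r)\subset\mathcal O$, then $f=0$ in $B(x_0,2r)$.*

The proposition implies the theorem. We use the unique continuation theorem [SS]: an $H^{2,1}$ solution of $\partial_tu=Lu$ in a connected cylinder that vanishes on $\omega\times(0,T)$, with $\omega$ nonempty and open, vanishes throughout the cylinder. This improves the conclusion of the proposition to $B(x_0,2r)\subset\mathcal O$. A chain of balls of one small radius $r$, with consecutive centres at distance at most $r$, then joins $\mathcal O$ to any point of $\Omega$. Hence $\mathcal O=\Omega$.

We now prove the proposition. Take $x_0=0$ and $r\le\min(d/4,T/2)$. Write $B_\rho=B(0,\rho)$ and $t_k=r/k$. Constants $C$ are independent of $r$ and of the indices $j,k,l$. Constants $C_r$ may also depend on $r$.

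### Step 1: bounds at positive times

We use the standard interior $L^2$ estimate. If $(\partial_t-L)\phi=g$ in $B_\rho\times(t_0,T)$, where $\rho\le2d$, then for $0<\delta\le1$ and $\theta>0$,

$$\bigl\||\partial_t\phi|+|\nabla\phi|+|\nabla^2\phi|\bigr\|_{L^2(B_{\rho-\delta}\times(t_0+\theta,T))}\le C(\delta^{-2}+\theta^{-1})\|\phi\|+C\|g\|.\tag{5.1}$$

The norms on the right are $L^2$ norms on the larger cylinder. This follows from Caccioppoli's inequality and $L^2$ regularity applied to a cutoff of $\phi$. Since $L$ is independent of $t$, difference quotients show that $u\in C^\infty((0,T];H^2_{\rm loc})$.

For $k\ge1$, set

$$K=2k+3\le5k,\qquad\delta=d/K,\qquad\theta=t_k/(2K),\qquad Q_l=B_{2d-l\delta}\times(l\theta,T).$$

Then $\delta^{-2}+\theta^{-1}\le Ck^2/r$, and $\|(\partial_t^lR)f\|\le C(25Mk^2)^l$ for $l\le K$. Apply (5.1) successively to $u,\partial_tu,\partial_t^2u,\dots$. We obtain a constant $A\ge25M$, independent of $x_0,r,k$, such that

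$$\|\partial_t^lu\|_{L^2(Q_l)}+\|\nabla\partial_t^{l-1}u\|_{L^2(Q_l)}\le C(Ak^2/r)^l\qquad(1\le l\le K).$$

Rescale the space variable by putting

$$v(x,t)=(\partial_tu)(rx,t),\qquad f_r(x)=f(rx),\qquad R_l(x,t)=(\partial_t^lR)(rx,t),$$

and write $v^{(l)}=\partial_t^lv$. Sobolev's inequality in $t$ gives

$$\|v^{(l)}(t)\|_{H^1(B_4)}\le C_rk^6(Ak^2/r)^l\qquad(0\le l\le2k,\quad t_k/2\le t\le t_k).\tag{5.2}$$

With $L_r=\sum g_{ij}(rx)\partial_i\partial_j+r\sum g_i(rx)\partial_i+r^2g_0(rx)$, the equation becomes

$$L_rv^{(l)}=r^2\bigl(v^{(l+1)}-R_{l+1}f_r\bigr),\qquad v=0\ \text{ for }|x|<1.\tag{5.3}$$

Also, $u(t)\to0$ in $H^1(B_d)$ as $t\downarrow0$, so $Lu(t)\to0$ in $H^{-1}(B_d)$. Therefore

$$v(t)\to f_r\quad\text{in }\mathcal D'(B_4)\text{ as }t\downarrow0.\tag{5.4}$$

### Step 2: a weighted estimate for the Taylor coefficients

Let $X=(x,y)\in\mathbb R^{n+1}$, let $\mathbb B_\rho$ denote the ball $|X|<\rho$, and put $\mathcal E_r=\partial_y^2+L_r$. We use the classical elliptic Carleman estimate [H, Chapter VIII]. For a sufficiently large fixed $\gamma$, the weight

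$$\varphi(X)=e^{-\gamma|X|^2}-e^{-9\gamma}$$

satisfies

$$\tau^{3/2}\|e^{\tau\varphi}V\|+\tau^{1/2}\|e^{\tau\varphi}\nabla V\|\le C\|e^{\tau\varphi}\mathcal E_rV\|\qquad(\tau\ge\tau_0)$$

for every $V\in H^2$ that is compactly supported in $\mathbb B_4$ and vanishes in $\mathbb B_1$. The constants $\gamma,\tau_0,C$ depend only on $n$, the ellipticity constant, the $C^1$ bounds of the principal coefficients and the sup norms of the others. They are therefore uniform in $r$ and $x_0$.

Note that $\varphi<1$ everywhere and $\varphi\le0$ outside $\mathbb B_3$. For functions of $x$, define

$$\|g\|_\tau=\|e^{\tau\varphi(\cdot,0)}g\|_{L^2(B_3)}.$$

Suppose $V\in H^2(\mathbb B_4)$ vanishes in $\mathbb B_1$. Choose $\chi\in C_c^\infty(\mathbb B_4)$ equal to $1$ on $\mathbb B_3$. Integrate $\partial_y(e^{2\tau\varphi}|\chi V|^2)$ over $y<0$ and apply the Carleman estimate to $\chi V$. Since $\varphi\le0$ on the support of $\nabla\chi$, we obtain

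$$\|V(\cdot,0)\|_\tau\le\frac C\tau\Bigl(\|e^{\tau\varphi}\mathcal E_rV\|_{L^2(\mathbb B_4)}+\|V\|_{H^1(\mathbb B_4)}\Bigr).\tag{5.5}$$

Define $\Lambda>0$ by requiring $\Lambda\varphi=A+2$ on $|X|=2$. Then choose $r_0\le\min(d/4,T/2)$ so that

$$4e^{2+\Lambda}Ar_0\le1.\tag{5.6}$$

Fix $r\le r_0$. For large $k$, $0\le j\le k$ and $t_k/2\le t\le t_k$, we apply (5.5) with $\tau=\Lambda k$ to

$$V(x,y)=\sum_{i=0}^{k-1}(-1)^i\frac{(ry)^{2i}}{(2i)!}\,v^{(j+i)}(x,t).$$

We have $V(\cdot,0)=v^{(j)}(t)$. By (5.3), the terms in $\mathcal E_rV$ telescope:

$$\mathcal E_rV=(-1)^{k-1}r^2\frac{(ry)^{2k-2}}{(2k-2)!}v^{(j+k)}-r^2f_r\sum_{i=0}^{k-1}(-1)^i\frac{(ry)^{2i}}{(2i)!}R_{j+i+1}.\tag{5.7}$$

There are three quantities to estimate.

*The first term of (5.7).* By (5.2), the inequality $(2k)!\ge(2k/e)^{2k}$ and (5.6), its weighted norm is at most

$$C_rk^8e^{\Lambda k}(4e^2Ar)^k(Ak^2/r)^j\le C_rk^8(Ak^2/r)^j.$$

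*The second term of (5.7).* We have $(j+i+1)!\le3^{j+i+1}j!\,i!$ and $(i!)^2\le(2i)!$. So the sum in (5.7) is bounded by

$$C(9M)^j(j!)^2\sum_{i\ge0}(144Mr^2)^i\le CA^j(j!)^2.$$

Since $\varphi(x,y)\le\varphi(x,0)$, the weighted norm of this term is at most

$$CA^j(j!)^2\bigl(\|f_r\|_{\Lambda k}+\|f_r\|_{L^2(B_4)}\bigr).$$

*The norm of $V$.* By (5.2),

$$\|V\|_{H^1(\mathbb B_4)}\le C_rk^7e^{4k\sqrt{Ar}}(Ak^2/r)^j,$$

and $4\sqrt{Ar}\le2/e<1$ by (5.6).

Inserting these bounds in (5.5) and using $j!\le k^j$, we get

$$\|v^{(j)}(t)\|_{\Lambda k}\le\frac CkA^j(j!)^2\|f_r\|_{\Lambda k}+C_re^k(Ak^2/r)^j.$$

Multiply by $t_k^j/j!$. Using $j!\le k^j$ again, and $(Ak)^j/j!\le e^{Ak}$, we arrive at the key estimate

$$\frac{t_k^j}{j!}\|v^{(j)}(t)\|_{\Lambda k}\le\frac Ck(Ar)^j\|f_r\|_{\Lambda k}+C_re^{(A+1)k}.\tag{5.8}$$

It holds for all large $k$, $0\le j\le k$ and $t_k/2\le t\le t_k$.

### Step 3: reaching the initial time

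Let

$$P_k(t)=\sum_{j=0}^{k-1}\frac{(t-t_k)^j}{j!}\,v^{(j)}(t_k).$$

Since $Ar\le1/2$, summing (5.8) gives

$$\|P_k(t)\|_{\Lambda k}\le\frac Ck\|f_r\|_{\Lambda k}+C_rke^{(A+1)k}\qquad(0\le t\le t_k).\tag{5.9}$$

Differentiating a Taylor polynomial with respect to its centre yields

$$P_{l+1}(t)-P_l(t)=\frac{(t-t_{l+1})^l}{l!}v^{(l)}(t_{l+1})-\int_{t_{l+1}}^{t_l}\frac{(t-t')^{l-1}}{(l-1)!}v^{(l)}(t')\,dt'.$$

We have $t_{l+1}\ge t_l/2$ and $t_l-t_{l+1}\le t_l/l$. By (5.6), also

$$(Ar)^l\|f_r\|_{\Lambda l}\le(Are^\Lambda)^l\|f_r\|_{L^2(B_3)}\le C_r.$$

Thus (5.8), with $j=k=l$, gives

$$\|P_{l+1}(t)-P_l(t)\|_{\Lambda l}\le C_re^{(A+1)l}\qquad(0\le t\le t_{l+1}).$$

Let $\|\cdot\|'_\tau$ denote the same weighted norm taken over $B_2$ instead of $B_3$. On $B_2$ we have $\Lambda\varphi(\cdot,0)\ge A+2$. Hence, for $l\ge k$ and $0\le t\le t_{l+1}$,

$$\|P_{l+1}(t)-P_l(t)\|'_{\Lambda k}\le C_re^{-(A+2)(l-k)}e^{(A+1)l}=C_re^{(A+2)k}e^{-l}.\tag{5.10}$$

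For any integer $p>k$,

$$v(t_p)=P_p(t_p)=P_k(t_p)+\sum_{l=k}^{p-1}(P_{l+1}-P_l)(t_p).$$

By (5.9) and (5.10), uniformly in $p$,

$$\|v(t_p)\|'_{\Lambda k}\le\frac Ck\|f_r\|_{\Lambda k}+C_re^{(A+2)k}.$$

Let $p\to\infty$. By (5.4) and weak lower semicontinuity of the norm, the same bound holds for $\|f_r\|'_{\Lambda k}$. Outside $B_2$ we have $\Lambda\varphi\le A+2$, so

$$\|f_r\|_{\Lambda k}\le\|f_r\|'_{\Lambda k}+C_re^{(A+2)k}.$$

For large $k$ we can absorb the term with the factor $C/k$. This gives

$$\bigl\|e^{k(\Lambda\varphi(\cdot,0)-A-2)}f_r\bigr\|_{L^2(B_2)}\le C_r.$$

The function $\Lambda\varphi(\cdot,0)-A-2$ is strictly positive in $B_2$. Letting $k\to\infty$, we conclude that $f_r=0$ in $B_2$. This proves Proposition 10 and Theorem 3. ∎

## References

[BK] A. L. Bukhgeim and M. V. Klibanov, *Global uniqueness of a class of multidimensional inverse problems*, Soviet Math. Dokl. 24 (1981), 244–247.

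[H] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[IKY] O. Yu. Imanuvilov, Y. Kian and M. Yamamoto, *Inverse parabolic problems of determining functions with one spatial-component independence by Carleman estimate*, arXiv:2009.09710.

[IY98] O. Yu. Imanuvilov and M. Yamamoto, *Lipschitz stability in inverse parabolic problems by the Carleman estimate*, Inverse Problems 14 (1998), 1229–1245.

[IY22] O. Yu. Imanuvilov and M. Yamamoto, *Inverse parabolic problems by Carleman estimates with data taken initial or final time moment of observation*, arXiv:2211.11930.

[IY23] O. Yu. Imanuvilov and M. Yamamoto, *Inverse parabolic problem with initial data by a single measurement*, arXiv:2305.04901.

[IY24] O. Yu. Imanuvilov and M. Yamamoto, *One-dimensional coefficient inverse problems by transformation operators*, arXiv:2407.12205.

[K] M. V. Klibanov, *Inverse problems and Carleman estimates*, Inverse Problems 8 (1992), 575–596.

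[LSU] O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, Amer. Math. Soc., 1968.

[Lin] F.-H. Lin, *A uniqueness theorem for parabolic equations*, Comm. Pure Appl. Math. 43 (1990), 127–136.

[R] V. G. Romanov, *Inverse Problems of Mathematical Physics*, VNU Science Press, 1987.

[SS] J.-C. Saut and B. Scheurer, *Unique continuation for some evolution equations*, J. Differential Equations 66 (1987), 118–139.
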